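# Universality of Ising fermions on s-embeddings without local regularity assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chelkak and Smirnov proved that the FK-Ising fermion converges on isoradial graphs whose angles are bounded away from zero. We prove convergence on every sequence of s-embeddings that approximates a uniformly space-like Lipschitz surface, in arbitrary simply connected domains. There is no assumption on angles, ratios of edge lengths, the rate of approximation or the smoothness of the surface. The limit depends only on the surface and the marked domain. In the same generality we prove Russo–Seymour–Welsh estimates, which shows that the assumption Exp-Fat is unnecessary. For maximal surfaces we also obtain the limit of the spin fermion, the crossing formula and convergence of interfaces to SLE(16/3).

## 1. Introduction

### 1.1. Universality on irregular graphs

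**1.1.1. Historical background.** Smirnov [Sm] proved conformal covariance of the FK-Ising fermion on the square lattice. Chelkak and Smirnov [CS] extended this to isoradial graphs with bounded angles, and also treated the spin fermion and crossing probabilities. Their argument uses a discrete Laplacian that is special to rhombic tilings.

Chelkak [Ch] introduced s-embeddings, which represent a general planar Ising model by a polygonal surface in the Minkowski space $\mathbb R^{2,1}$. He proved convergence of the FK fermion when the surface is flat up to $O(\delta)$ and the tiling has *bounded geometry*: edges comparable to $\delta$ and angles bounded below. Park [Pa] proved convergence to SLE(16/3) for tilings of bounded geometry that closely approximate a maximal surface. Smooth domains were treated in Mahfouf's thesis; see the account in [M2].

Results for general surfaces have used two hypotheses from [CLR]. The first, $\mathrm{Lip}(\kappa,\delta)$, says that the surface is uniformly space-like above scale $\delta$. It plays the role of criticality and cannot be dropped [M1, §5.2]. The second, Exp-Fat, restricts chains of very thin tiles. Under both, Mahfouf proved RSW estimates [M1] and convergence of full-plane fermions [M2]. Chelkak and Wei [CW] proved RSW estimates with arbitrary boundary conditions in rough domains, assuming bounded geometry. They note that it is unknown whether Exp-Fat is needed even for circuits in annuli [CW, Remark 1.1].

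**1.1.2. Our results.** We prove convergence of the FK fermion under $\mathrm{Lip}(\kappa,\delta)$ alone, for every limit surface and every simply connected domain. Two facts replace the Laplacian. First, the ratio of two s-holomorphic functions is monotone along suitable lattice paths, however degenerate the tiles are. Second, the level lines of the primitive of a squared fermion can be bent slightly at every scale. Together with light cones, this supplies barriers near a rough boundary.

**1.1.3. Related ideas and limitations.** We use the random walk estimates of [CLR] and the comparison principle that [Ch] attributes to Park. Monotone paths are a discrete form of Stoïlow's path lifting. Our barrier follows Hopf's, and the trapping argument in §3.4 was suggested by the curvature game of Kohn and Serfaty [KS]. For harmonic functions on orthodiagonal maps, local regularity assumptions were removed in [GJN].

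We identify the limits of crossing probabilities, of the spin fermion and of interfaces only for maximal surfaces. The spin fermion is normalized in the bulk, whereas [CS] normalizes it at a flat piece of boundary. Our crossing estimates do not contain the theorem of [CW] on arbitrary boundary conditions.

### 1.2. Setup and main results

An *s-embedding* is a locally finite edge-to-edge tiling of $\mathbb C$ by non-degenerate, possibly non-convex, tangential quadrilaterals (*quads*). Its vertices are alternately black and white, and there is a function $Q$ with
$$Q(v^\bullet)-Q(v^\circ)=|v^\bullet-v^\circ|$$
along each edge. The bisectors of a quad meet at its center and cut it into four triangles. We extend $Q$ continuously, so that its gradient on each triangle is the unit vector along the edge from $v^\circ$ to $v^\bullet$. Thus $Q$ is 1-Lipschitz. The Ising parameter $\theta\in(0,\frac\pi2)$ of a quad is given in terms of its half-angles by
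$$\tan^2\theta=\frac{\sin\phi_0^\bullet\,\sin\phi_1^\bullet}{\sin\phi_0^\circ\,\sin\phi_1^\circ}.$$

Our only assumption is that, for a fixed $\kappa<1$,
$$|Q(z)-Q(z')|\le\kappa|z-z'|\quad\text{whenever }|z-z'|\ge\delta. \tag{Lip}$$
In particular, edges are shorter than $\delta$. Positive constants $c,C,\beta$ depend only on $\kappa$ unless we indicate otherwise.

In the limit theorems, $\delta\to0$ and $Q^\delta\to\vartheta$ locally uniformly. With $Q^\delta(0)=0$, this always holds along a subsequence. Discrete domains converge in the Carathéodory sense, with marked points understood as prime ends.

Call a continuous function $f$ *$\vartheta$-holomorphic* if both forms
$$f\,dz+i\bar f\,d\vartheta,\qquad \operatorname{Im}(f^2dz)+|f|^2d\vartheta$$
are closed, and write $h_f$ for a primitive of the second one. The metric $|dz|^2-d\vartheta^2$ has a quasiconformal isothermal coordinate $\zeta$. Maps conformal in $\zeta$ are called *$\vartheta$-conformal*. We say that $\vartheta$ is *maximal* in $\Omega$ if $z$ and $\vartheta$ are harmonic functions of $\zeta$ there.

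The fermion $F^\delta$ and its primitive $H^\delta$ are defined in Section 2.

**Theorem A (FK fermion).** *Let Dobrushin domains $(\Omega^\delta;a^\delta,b^\delta)$ converge to $(\Omega;a,b)$, where $a\ne b$. Up to sign, there is a unique $\vartheta$-holomorphic $f$ in $\Omega$ with a primitive $h_f:\Omega\to[0,1]$ that tends to $0$ on the open arc $(ab)$ and to $1$ on $(ba)$. For a suitable choice of signs, $F^\delta\to f$ and $H^\delta\to h_f$ locally uniformly.*

*If $\vartheta$ is maximal in $\Omega$, then $h_f=\operatorname{Im}\Phi$, where $\Phi$ maps $(\Omega;a,b)$ $\vartheta$-conformally onto $(\mathbb R\times(0,1);-\infty,+\infty)$. If $\vartheta=0$, then $f=\sqrt{\Phi'}$.*

The case $\vartheta=0$ contains all isoradial graphs of vanishing mesh, with no condition on the angles. It also contains the circle patterns of [Li] whenever the largest radius tends to zero.

**Theorem B (spin fermion).** *Let $\Omega^\delta\to\Omega$, let the black arcs shrink to a prime end $a$, and let $\vartheta$ be maximal in $\Omega$. Fix $z_0\in\Omega$. Then, up to signs, $F^\delta/\sqrt{H^\delta(z_0)}$ converges locally uniformly to the $\vartheta$-holomorphic $f$ with $h_f=\operatorname{Im}\Psi$. Here $\Psi:\Omega\to\mathbb H$ is $\vartheta$-conformal, $\Psi(a)=\infty$ and $\Psi(z_0)=i$.*

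For a quadrilateral with alternating boundary conditions, let $\mathrm P$ be the probability that its two wired arcs are connected, under the loop measure of §2.1.

**Theorem C (crossing probabilities).**

1. *If each of the four arcs has harmonic measure at least $t$ from a point at distance at least $C(t)\delta$ from the boundary, then $c(t)\le\mathrm P\le1-c(t)$.*
2. *For $r\ge C\delta$, an annulus of radii $r,2r$ with free boundary conditions contains an open circuit around its hole with probability at least $c$.*
3. *Let the quadrilaterals converge to one in which $\vartheta$ is maximal and which is $\vartheta$-conformally equivalent to $(\mathbb H;0,1-u,1,\infty)$, with $0<u<1$ and the arc $(1-u,1)$ wired. Then*
$$\mathrm P^\delta\to\frac{\sqrt{1-\sqrt{1-u}}}{\sqrt{1-\sqrt u}+\sqrt{1-\sqrt{1-u}}}.$$

**Theorem D (interfaces).** *In Theorem A, let $\vartheta$ be maximal in $\Omega$. Let $\varphi^\delta:(\Omega^\delta;a^\delta,b^\delta)\to(\mathbb H;0,\infty)$ be $\vartheta$-conformal, with $|\varphi^\delta(z_0)|=1$ at a fixed $z_0\in\Omega$. Then the images of the FK interfaces converge in law to chordal SLE(16/3), uniformly in the spherical metric up to reparametrization.*

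### 1.3. Organization of the paper

Section 2 recalls the model. Section 3 contains the two main estimates: a bound on a fermion in terms of its primitive (Theorem 3.5), and continuity of the primitive at a rough boundary (Proposition 3.9). Sections 4–7 prove Theorems A–D. The Appendix states the estimates that we quote.

## 2. The FK-Ising model and its fermion

The material of this section comes from [CS, §2] and [Ch, §2].

### 2.1. Loop representation

Cutting a quad from a vertex through the center to the opposite vertex gives two *half-quads*. The *apex* of a half-quad is its vertex off the cut.

A *discrete domain* is a bounded simply connected domain glued from *inner* quads and half-quads. Seen from inside, its boundary consists of the cuts and of some marked edges. The marked edges separate white (free) arcs from black (wired) arcs. An apex has the color opposite to that of its arc. A *Dobrushin domain* has two marked edges $a,b$, a white arc $(ab)$ and a black arc $(ba)$.

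In each inner quad, either the black or the white diagonal is open, with weight $\sin\frac\theta2$ or $\sin(\frac\pi4-\frac\theta2)$ respectively. Black and white clusters are separated by loops, each of weight $\sqrt2$, and by interfaces joining the marked edges. We draw these as simple curves through midpoints of edges.

### 2.2. The discrete boundary value problem

Each edge has two *roots* $\xi=\pm[i(v^\circ-v^\bullet)]^{1/2}$. Roots of two adjacent sides of a quad are *matched* if they are continuations of each other across the angle. Matching around a simple loop changes the sign.

Let $\xi_0,\xi_1,\xi_2$ be matched roots of three consecutive sides, the last two meeting at a black vertex. They satisfy the propagation equation
$$\xi_1=\xi_2\cos\theta+\xi_0\sin\theta. \tag{2.1}$$

A complex function $F$ on quads is *s-holomorphic* if $X_F(\xi):=\operatorname{Re}(F\xi)$ is the same on both sides of each edge. Such functions form a real vector space containing the constants.

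In a discrete domain, an *admissible* function is an odd real function $X_F$ on the roots of all edges with two properties. It has the form $\operatorname{Re}(F\xi)$ on each inner quad, and it takes equal values on the matched sides of each half-quad. The second property is the Riemann boundary condition.

In a Dobrushin domain, fix a root at $b$ and match it along the interface. The *fermion* is defined by
$$X_F(\xi)=2^{-1/2}\big(\mathbb P[\xi\text{ is visited}]-\mathbb P[-\xi\text{ is visited}]\big).$$
It is admissible. Indeed, the local rearrangement of [CS, Proposition 2.2 and Lemma 3.4] uses only the weights and the sign rule, and shows that $X_F$ satisfies (2.1). On a quad, the real solutions of (2.1) are spanned by $\operatorname{Re}\xi$ and $\operatorname{Im}\xi$.

For s-holomorphic $F,G$, define a primitive by
$$H_{F,G}(v^\bullet)-H_{F,G}(v^\circ)=2X_F(\xi)X_G(\xi),\qquad H_F:=H_{F,F}.$$
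For constants $A,B$ this is
$$L_{A,B}(z)=\operatorname{Im}(ABz)+\operatorname{Re}(A\bar B)\,Q(z).$$
Hence, in a simply connected region, $H_{F,G}$ extends continuously and equals $L_{F,G}+\mathrm{const}$ on each quad.

For admissible $F$, the function $H_F$ is constant on the vertices of each arc. We give it the same value along the cuts and interpolate affinely on the triangles of half-quads. For the fermion we normalize $H=0$ on $(ab)$, so that $H=1$ on $(ba)$.

A rotation of the plane multiplies all $F$ by a unimodular constant. Exchanging the colors replaces $(Q,F,H)$ by $(-Q,iF,-H)$. We use both symmetries freely.

## 3. S-holomorphic functions under (Lip)

### 3.1. Preliminaries and the comparison principle

Write $z=x+iy$ and $p=L_{1,1}=y+Q$. Then
$$dH_{F,1}=\operatorname{Re}F\,dp+\operatorname{Im}F\,dx,\qquad dH_{F,i}=\operatorname{Re}F\,dx+\operatorname{Im}F\,d(Q-y). \tag{3.1}$$
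The map $z\mapsto x+ip=z+iQ$ is onto. It changes distances larger than $\delta$ by a factor between $1-\kappa$ and $2$. Since $p$ is nondecreasing in $y$, a generic level set of $p$ is a polygonal curve along which $x$ is monotone. These curves correspond to the special cuts of [Ch, §5].

Let $\xi_1,\xi_2$ be matched roots at a black vertex of a quad. The bisector there has direction $-i\xi_1\xi_2$, and the derivative of $L_{A,B}$ along it is
$$-\frac{X_A(\xi_1)X_B(\xi_2)+X_A(\xi_2)X_B(\xi_1)}{|\xi_1\xi_2|}. \tag{3.2}$$

We need Park's comparison principle up to the boundary, so we include a proof.

**Lemma 3.1.** *Let $F$ be admissible in $\Omega$. Let $V\subset\Omega$ be open and contain no apex of a black arc. If $G$ is s-holomorphic in a simply connected neighborhood of $\overline V$, then $H_F-H_G$ is bounded above in $V$ by its upper limit at $\partial V$.*

*Proof.* After adding a small generic constant to $G$, we may assume that $H_F-H_G$ is nonconstant on each side of each triangle. A local maximum is then strict, and lies at a center or a vertex.

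Put $A=F+G$ and $B=F-G$, so that $H_F-H_G=H_{A,B}$ on inner quads. Since $Q$ is 1-Lipschitz, $L_{A,B}$ does not decrease in the direction of fastest growth of $\operatorname{Im}(ABz)$. This excludes centers.

At a black local maximum, $|X_F|>|X_G|$ on all incident edges. So $X_A$ and $X_B$ both have the sign of $X_F$. Going around the vertex, $X_F$ changes sign across some angle. By admissibility this angle belongs to an inner quad. There (3.2) is positive, a contradiction.

At a white vertex of $V$ all quads are inner. The same argument applies after exchanging both the colors and the roles of $F,G$. ∎

At an apex of a black arc, $H_F$ is at most its value on that arc. Taking $G=0$ and using color symmetry, we see that $H_F$ lies between its extreme boundary values.

### 3.2. Monotone paths

A *value of $F$ on an edge*, or at a point of that edge, is a convex combination of its values on the two adjacent quads. We say that an edge *carries the ratio* $t\in\mathbb R$ if $0$ is a value of $F-tG$ on it. In that case $X_F=tX_G$ on the edge.

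**Lemma 3.2.** *Let $F,G$ be s-holomorphic on the quads meeting a compact set $R$, with $|G-\alpha|\le|\alpha|/2$ for a constant $\alpha\neq0$. Suppose that an edge in $R$ carries the ratio $t_0$. Then some path of edges starts at an endpoint of this edge, leaves $R$, and carries ratios $t_0\le t_1\le t_2\le\cdots$.*

*Proof.* First assume that $X_G\ne0$ on all edges and $\operatorname{Im}(F\bar G)\ne0$ on all quads. Call an edge *nodal* if $\operatorname{Im}(F\bar G)$ changes sign across it, and orient it with the positive side on the left. By continuity along convex combinations, a nodal edge carries the ratio $X_F/X_G$. Assume also that the initial edge is nodal.

Parametrize the directions at a vertex $v$ by half-angles $\phi$, so that an edge of direction $\phi$ has its roots in $e^{i\phi}\mathbb R$. Using the values on the quad in direction $\phi$, put
$$t(\phi)=\frac{\operatorname{Re}(Fe^{i\phi})}{\operatorname{Re}(Ge^{i\phi})},\qquad\text{so that}\qquad t'(\phi)=-\frac{\operatorname{Im}(F\bar G)}{\operatorname{Re}(Ge^{i\phi})^2}.$$
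The numerator and denominator of $t$ are continuous and change sign under $\phi\mapsto\phi+\pi$.

The denominator has exactly one zero modulo $\pi$. Indeed, its zeros lie within $\pi/6$ of $\pi/2-\arg\alpha$, and its derivative is negative at each of them. So on the period between two poles, $t$ tends to $+\infty$ at one end and to $-\infty$ at the other.

Incoming nodal edges are the local minima of $t$, and outgoing ones are its local maxima. Moving from a local minimum towards the end where $t\to-\infty$, we meet a higher local maximum. Thus every nodal edge is followed by one with a larger ratio. No edge repeats, so the path leaves $R$.

In general, put $D=F-t_0G$. All sides of a quad with $D=0$ carry $t_0$. Walking through such quads, we either leave $R$ or reduce to an initial edge on which the values of $D$ form a nontrivial segment containing $0$.

Now add successively smaller constants to $G$ and $D$. First make $X_G\neq 0$ everywhere. Then move $0$ into the interior of the segment, which makes the edge nodal. Finally make $\operatorname{Im}(D\bar G)\neq0$ everywhere. Apply the first case and let the constants tend to zero. There are finitely many possible paths, and the ratios are bounded, so a subsequence gives the required path. ∎

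We will combine the lemma with summation by parts. If the increments of $A$ along a path are $s_k$ times those of $B$, with $s_k$ monotone, then on that path
$$\operatorname{osc}A\le3\max|s_k|\cdot\operatorname{osc}B. \tag{3.3}$$

**Lemma 3.3.** *If $F$ is s-holomorphic with $|\operatorname{Im}F|\le1$ in $B(z,Cr)$, and $r\ge C\delta$, then $\operatorname{osc}_{B(z,r)}F\le C$.*

*Proof.* Take $z=0$, $Q(0)=0$ and $r=1$. Let $\lambda$ lie between two values of $\operatorname{Re}F$ in $B(0,1)$. Then $F-\lambda$ has an imaginary value on an edge meeting this ball.

Lemma 3.2 with $G=i$ gives a path $\gamma_\lambda$ from there to $\partial B(0,3)$ on which $F$ has values $\lambda+it_k$. The $t_k$ are monotone and $|t_k|\le1$. By (3.1) and (3.3),
$$\operatorname{osc}_{\gamma_\lambda}(H_{F,1}-\lambda p)+\operatorname{osc}_{\gamma_\lambda}(H_{F,i}-\lambda x)\le C. \tag{3.4}$$

One of the ranges $x(\gamma_\lambda)$, $p(\gamma_\lambda)$ has length at least $c$. So we can split the $\lambda$'s into $C$ classes such that, within each class, the ranges of one fixed coordinate contain a common interval of length $c/2$. Take $\lambda,\lambda'$ in one class.

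If the coordinate is $x$, join the two paths by vertical segments at the two ends of the interval. By (3.1), $H_{F,i}$ changes by $O(1)$ on these segments. If the coordinate is $p$, join them along two generic level curves of $p$ near the ends. On these curves $dH_{F,1}=\operatorname{Im}F\,dx$ and $x$ is monotone, so $H_{F,1}$ changes by $O(1)$.

In both cases (3.4) gives $|\lambda-\lambda'|\le C$. The interval of $\lambda$'s is therefore covered by $C$ sets of diameter $C$. ∎

### 3.3. Test functions

Take any point as the origin, and normalize $Q$ and all primitives to vanish there. Define a curved rectangle and its two *gates* by
$$R_\rho=\{|x|\le N\rho,\ |p|\le\rho\},\qquad \{x=\pm N\rho,\ |p|\le c_0\rho\}.$$

**Lemma 3.4.** *There are $N,c_0>0$, depending only on $\kappa$, with the following property. For $\rho\ge C\delta$ there are s-holomorphic $K_1,K_2$ near $R_\rho$ such that $|K_j|\le C$, $K_j(0)=0$, and on both gates*
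$$\operatorname{Im}K_1\ge c,\qquad H_{K_2,1}\ge c\rho .$$
*If $0$ lies on an edge, $K_j(0)$ may mean any prescribed convex combination.*

*Proof.* The estimates below tolerate errors $O(\delta)$ in position. So, after an arbitrarily small rotation, we may assume that no edge is vertical.

Let $\omega_\pm$ be the probability that the walk of §A.1 leaves $\{|x|<(N+1)\rho,\ |p|<2\rho\}$ through its right or left side. Iterating the crossing estimate (A1), we obtain in $R_\rho$
$$\omega_\pm\ge c\ \text{ where }\pm x\ge(N-1)\rho,\qquad \omega_\pm\le Ce^{-cN}\ \text{ where }\pm x\le\rho .$$
The constants here do not depend on $N$. The second bound holds because, in each stretch of length $\rho$, the walk exits through the top or bottom with probability at least $c$.

By §A.1, $\omega_++\omega_-$ and $\omega_+-\omega_-$ are imaginary parts of s-holomorphic functions. Subtract their values at $0$ to obtain $K_1$ and $K_2$. On the gates, $\operatorname{Im}K_1\ge c-Ce^{-cN}$. Along a generic level curve $p\approx0$, the increment of $H_{K_2,1}$ from $x=0$ to either end is
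$$\int_0^{\pm N\rho}\operatorname{Im}K_2\,dx\ge(c-CNe^{-cN})\rho .$$

Fix $N$ so that both bounds are positive. Lemma 3.3, applied along chains of balls, gives $|K_j|\le C$ in a $c\rho$-neighborhood of $R_\rho$. Hence $H_{K_2,1}$ has bounded gradient there, and its lower bound extends to the gates if $c_0$ is small. ∎

For $G=1+\varepsilon K_j$ we have, in $R_\rho$,
$$H_G=p+2\varepsilon H_{K_j,1}+O(\varepsilon^2\rho)=p+O(\varepsilon\rho). \tag{3.5}$$

### 3.4. Regularity of s-holomorphic functions

The next theorem extends [CS, Theorem 3.12]. It rules out the exponential blow-up left open in [Ch, §2.6].

**Theorem 3.5.** *If $F$ is s-holomorphic in $B(z,r)$ and $r\ge C\delta$, then*
$$|F(z)|^2\le Cr^{-1}\operatorname{osc}_{B(z,r)}H_F .$$

*Proof.* By scaling, assume that $\operatorname{osc}H_F\le1$ in $B(0,C_0)$, where $C_0$ is a large constant and $\delta$ is small. We must bound $|F(0)|$. We show that a large value could be increased indefinitely within a bounded region.

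*Step 1: moving a large value.* Let $\varepsilon,\rho$ be small, with $\rho\ge C\delta$. Let $Z$ be a value of $F$ at $z$ with $|Z|^2\ge1/(\varepsilon^2\rho)$, and put $\alpha=Z/|Z|$. We claim that there is a value $Z'$ at a point $z'$ with
$$|z'-z|\le C\rho,\qquad |Z'|\ge(1-C\varepsilon)|Z|,$$
and with whichever of the following two properties we choose:
$$\text{(turn)}\quad c\varepsilon\le\arg(Z'/Z)\le C\varepsilon;\qquad\quad\text{(push)}\quad L_{\alpha,\alpha}(z')-L_{\alpha,\alpha}(z)\le-c\varepsilon\rho .$$

Translate and rotate so that $z=0$ and $Z>0$. Apply Lemma 3.2 in $R_\rho$ with $G=1+\varepsilon K_j$ and $t_0=Z$. Along the path, the increments of $H_G$ are $t_k^{-2}$ times those of $H_F$. By (3.3), $|H_G|\le3\varepsilon^2\rho$ on the path.

By (3.5), $p=O(\varepsilon\rho)$ on the path, so it leaves $R_\rho$ at a point $z'$ of a gate. There $F$ has a value $Z'=tG(z')$ with $t\ge Z$. For $j=1$ this is a turn. For $j=2$, (3.5) gives $p(z')\le-c\varepsilon\rho$, which is a push.

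*Step 2: amplifying a large value.* Fix $\Lambda>1$ and a small $\rho_1>0$. We claim that if $|Z|$ is large and $\delta$ is small, then $F$ has a value of modulus at least $\Lambda|Z|$ within $2\rho_1$ of $z$.

Otherwise, the Hölder estimate (A2) gives $|F-Z|\le\frac{1-\kappa}{10}|Z|$ in a ball $B(z,\rho_2)$, where $\rho_2=\rho_2(\Lambda,\rho_1)$. Now $L_{Z,Z}$ increases by at least $(1-\kappa)|Z|^2\rho_2$ along one radius of this ball. Thus $\operatorname{osc}H_F\ge c|Z|^2\rho_2>1$, a contradiction.

*Step 3: trapping.* Normalize $Q(0)=0$ and put
$$\ell(z)=|z|+Q(z).$$
The set $\{\ell\le1\}$ lies between $B(0,\frac12)$ and $\overline B(0,\frac1{1-\kappa})$. Let $Z$, attained at $z$, be a value of largest modulus in this set. Suppose that $|Z|$ is large. If $\ell(z)\le\frac12$, Step 2 is already a contradiction.

Otherwise $|z|\ge\frac14$. Rotate so that $z\in i\mathbb R_+$. Then $\ell=p+O(\rho^2)$ in $B(z,C\rho)$. Perform the following moves.

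1. Amplify by $\Lambda$ at scale $\rho_1$.
2. Make at most $C/\varepsilon_1$ turns with parameters $\varepsilon_1,\rho_1$, until the argument of the value is $O(\varepsilon_1)$.
3. Make one push with parameters $\varepsilon,\rho$.

The turns and the push multiply the modulus by at least a constant $c_1$ that does not depend on the parameters. Take $\Lambda=2/c_1$. During the push, $L_{\alpha,\alpha}-p$ has gradient $O(\varepsilon_1)$. The total change of $\ell$ is therefore at most
$$C\rho_1/\varepsilon_1-c\varepsilon\rho+C\varepsilon_1\rho+C\rho^2 .$$
This is negative if we fix $\varepsilon$, then $\rho,\varepsilon_1\ll\varepsilon$, and then $\rho_1\ll\varepsilon_1\varepsilon\rho$.

We have found a value of modulus at least $2|Z|$ in $\{\ell\le1\}$, a contradiction. All parameters depend only on $\kappa$, so $|Z|\le C$. ∎

### 3.5. Beurling and Harnack estimates

A continuous function $U\ge0$ is a *subsolution* if $U-H_G$ satisfies the maximum principle in every relatively compact open set $V$ on which $U>0$, for every $G$ as in Lemma 3.1. That lemma shows that $(H_F-\mathrm{const})_+$ is a subsolution away from the apexes of black arcs.

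The class of subsolutions is preserved by positive multiples, by $U\mapsto(U-s)_+$ for $s>0$, and by setting $U$ to zero on some components of $\{U>0\}$. By color symmetry, all estimates below also apply to $(\mathrm{const}-H_F)_+$.

**Lemma 3.6.** *Let $U\le1$ be a subsolution in $B(z,Cr)$, where $r\ge C\delta$. If $U=0$ in $B(z,r)$, then $U\le1-c$ in $B(z,2r)$.*

*Proof.* Take $z=0$, $Q(0)=0$ and $r=1$, and let $\ell$ be as above. Since $\ell\le4$ in $B(0,2)$, it suffices to show for a small constant $\rho$ that
$$U+e^{-\ell/\rho}\le1+e^{-5/\rho}\quad\text{on }\{|z|\ge1\}.$$
Otherwise the left side has a maximum at a point $z_*$ with $1-\kappa\le\ell(z_*)<5$ and $U(z_*)>\frac12$.

Rotate so that $z_*\in i\mathbb R_+$, and center the coordinates $x,p$ and the set $R_\rho$ at $z_*$. Then $\ell-\ell(z_*)=p+O(\rho^2)$ in $R_\rho$. Put $\lambda=\rho^{-1}e^{-\ell(z_*)/\rho}$. Since $1-e^{-s}\le s-s^2/3$ for $|s|\le1$,
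$$U-U(z_*)\le\lambda\Big(p-\frac{p^2}{3\rho}+C\rho^2\Big)\quad\text{in }R_\rho .$$

Let $G=\sqrt\lambda\,(1+\varepsilon K_2)$. By (3.5), $H_G\ge\lambda(p+c\varepsilon\rho)$ on the gates. On the rest of $\partial R_\rho$ we have $|p|\ge c_0\rho$ and $H_G\ge\lambda(p-C\varepsilon\rho)$. Choose $\varepsilon$ small, and then $\rho\ll\varepsilon$.

The function $U-U(z_*)-H_G$ is now negative on $\partial R_\rho$. It is also negative where $U=0$, because $|H_G|\le C\lambda\rho<\frac12$. But it vanishes at $z_*$. This contradicts the maximum principle in $\{U>0\}\cap\operatorname{int}R_\rho$. ∎

Applied to $(U-1+s)_+/s$, the lemma propagates a bound $U\le1-s$ along a chain of balls. At each step $s$ loses a constant factor.

**Proposition 3.7.** *Let $U\le1$ be a subsolution in $\{r<|z|<R\}$, where $r\ge C\delta$ and $R\ge16r$. If $U$ vanishes on a curve crossing this annulus, then $U\le(r/R)^\beta$ on $\{|z|=\sqrt{rR}\}$.*

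*Proof.* First let $R=16r$. The curve passes through a point with $|z|=4r$ and leaves the square of side $r$ centered there. So a subarc joins the long sides of a $3r\times\frac r2$ rectangle in the annulus, staying in its middle third.

In this rectangle, the subarc splits $U$ into the maximum of two subsolutions, each vanishing near one end. By Lemma 3.6, both are at most $1-c$ on a ball of radius $cr$ at the center. Propagating this bound around the circle gives $U\le1-c'$ on $\{|z|=4r\}$.

In general, the supremum of $U$ over $\{4^kr\le|z|\le4^{-k}R\}$ therefore decreases by a factor $1-c'$ with each $k$. ∎

**Corollary 3.8.** *If $F$ is s-holomorphic with $H_F\ge0$ in $B(z,Cr)$, and $r\ge C\delta$, then $\max H_F\le C\min H_F$ on $\overline B(z,r)$.*

*Proof.* We argue as in [CS, Proposition 3.11]. Let $M>0$ be the maximum. By the maximum principle, $H_F>M/2$ along a curve from $B(z,r)$ to $\partial B(z,16r)$. Proposition 3.7, applied to $(1-2H_F/M)_+$, gives $H_F\ge cM$ on $\partial B(z,4r)$, and hence inside. ∎

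### 3.6. Continuity at a rough boundary

**Proposition 3.9.** *For each $\varepsilon>0$ there is $\eta=\eta(\varepsilon,\kappa)>0$ with the following property. Let $\chi$ map $\mathbb D$ conformally onto a bounded polygonal domain $D$, with $\delta\le\eta\operatorname{dist}(\chi(0),\partial D)$. Let a continuous $U\ge0$ tend to zero on a boundary arc $E$, and be a subsolution at inner distance more than $\delta$ from the complementary arc. Then*
$$U(\chi(w))\le\varepsilon\sup_{|w'-w|<\varepsilon}U(\chi(w'))$$
*whenever $|w|>1-\eta$ and $w$ is at distance at least $\varepsilon$ from $\partial\mathbb D\setminus\chi^{-1}(E)$.*

*Proof.* Normalize $\chi(0)=0$ and $\operatorname{dist}(0,\partial D)=1$. In this proof, $B_s$ denotes a spherical disc of radius $s$.

By (A3), there is a crosscut $\sigma$ separating $\chi(w)$ from $0$ whose preimage is a small circular arc around $w/|w|$. It lies in a disc $B_r$ centered on $\sigma$, where $r=r(\eta)\to0$ as $\eta\to0$. We may take $r\ge C\delta$.

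By (A4), we can fix a small $R=R(\varepsilon)$ such that the component of $D\cap B_{2R}$ containing $\sigma$ has preimage in $B(w,\varepsilon/2)$. Let $V$ be the component of $D\cap B_R$ containing $\sigma$. Then $U\mathbf 1_V$ is a subsolution in $B_R\cap\mathbb C$. It vanishes on $\partial D$, which crosses $B_R\setminus B_r$.

This ring contains a separating Euclidean annulus whose inner radius is at least $C\delta$ and whose ratio of radii tends to infinity as $r\to0$. One centers it at $0$ if $\sigma$ is within spherical distance $\sqrt{rR}$ of $\infty$, and on $\sigma$ otherwise.

For small $\eta$, Proposition 3.7 gives the required bound on the middle circle of this annulus. The maximum principle extends it first to $\sigma$, and then to the part of $D$ cut off by $\sigma$. ∎

## 4. Convergence of the FK fermion

### 4.1. The continuous problem

**Lemma 4.1.** *Let $f,g$ be $\vartheta$-holomorphic in a simply connected domain. If $h_f-h_g$ attains its maximum, then it is constant.*

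*Proof.* Let $I_f$ be a primitive of $f\,dz+i\bar f\,d\vartheta$. Its Jacobian is at least $(1-\kappa)|f|^2$, and $|dI_f|\le2|f|$. So $I_f$ is quasiregular.

We first show that a nonconstant $f$ takes each value on a discrete set. Use the bi-Lipschitz coordinates $x$ and $p=y+\vartheta$, and put $n=\vartheta-y$ and $u=\operatorname{Im}I_f$. As in (3.1), $f=u_p+iu_x$, and closedness of $d\operatorname{Re}I_f=u_p\,dx+u_x\,dn$ reads
$$\partial_p(u_p+n_xu_x)-\partial_x(n_pu_x)=0 .$$
This equation is uniformly elliptic, by the Jacobian bound.

Mollify $n$, which preserves ellipticity, and solve the equation in a small disc with the boundary values of $u$. The solutions converge to $u$ in $W^{1,2}$. For smooth $n$ the equation becomes $u_{pp}+n_xu_{xp}-n_pu_{xx}=0$. Hence their complex gradients are uniformly quasiregular [GT, §12.2]. So is the limit $f$, up to orientation, and discreteness follows.

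Now suppose that $f,g$ do not both vanish at $z_0$. Name the functions $f\pm g$ as $A,B$, so that $B(z_0)\ne0$. Then
$$d(h_f-h_g)=\operatorname{Im}(B\,dI_A).$$
So the map $\operatorname{Re}(B(z_0)I_A)+i(h_f-h_g)$ has differential $B(z_0)\,dI_A+o(|dI_A|)$ near $z_0$. It is quasiregular there, hence open or constant. A maximum at $z_0$ thus forces $h_f-h_g$ to be locally constant.

Unless $f\equiv g\equiv0$, the common zeros are discrete. It only remains to exclude a strict maximum at a common zero. Add a small generic constant to one of $f,g$, choosing it so that the other is not identically zero. The new difference has an interior maximum in a small disc, is nonconstant there, and has no common zeros in it. This contradicts the previous paragraph. ∎

The next fact is known [Ch, §2.7]. We recall its short proof to fix notation.

**Lemma 4.2.** *Let $\vartheta$ be maximal. Put $\mu=\sqrt{z_\zeta}$, $\nu=\vartheta_\zeta/\mu$ and $\hat f=f\mu+i\bar f\nu$. If $f$ is $\vartheta$-holomorphic, then $\hat f$ is holomorphic in $\zeta$ and $h_f=\operatorname{Im}\int\hat f^{\,2}d\zeta$.*

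*Proof.* The functions $\mu,\nu$ are holomorphic. Since $\zeta$ is isothermal, $\bar z_\zeta=\nu^2$ and $|\nu|<|\mu|$. Direct substitution gives
$$2i\,\partial_\zeta h_f=\hat f^{\,2},\qquad \partial_\zeta I_f=\mu\hat f,\qquad \partial_{\bar\zeta}I_f=i\,\overline{\nu\hat f}.$$
Thus $\mu\,\partial_{\bar\zeta}\hat f=i\,\overline{\nu\,\partial_{\bar\zeta}\hat f}$ as distributions. As $|\nu|<|\mu|$, this forces $\partial_{\bar\zeta}\hat f=0$. ∎

### 4.2. Proof of Theorem A

*Step 1: subsequential limits.* We have $0\le H^\delta\le1$. By Theorem 3.5 and (A2), along subsequences $F^\delta\to f$ and $H^\delta\to h$ locally uniformly, with $f$ continuous. Since $\nabla Q^\delta\to\nabla\vartheta$ weakly-$*$, the function $f$ is $\vartheta$-holomorphic and $h=h_f$. It inherits the bound $|f|^2\le C/\operatorname{dist}(\cdot,\partial\Omega)$ and the estimate (A2) at all scales.

Let $\omega(z)$ be the Euclidean harmonic measure of $(ba)$. Apply Proposition 3.9 to $H^\delta$ and $1-H^\delta$, using the uniformization that puts $a,b$ at $\mp1$ and $z$ on the imaginary axis. We obtain, uniformly in $z$,
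$$h(z)\to0\ \text{ as }\omega(z)\to0,\qquad h(z)\to1\ \text{ as }\omega(z)\to1. \tag{4.1}$$

*Step 2: all limits agree.* Let $h,\tilde h$ be two such limits for the same $\vartheta,\Omega,a,b$. Suppose that $M=\sup(h-\tilde h)>0$, and take a maximizing sequence $z_n$. By (4.1), $\omega(z_n)$ stays away from $0$ and $1$.

Translate $z_n$ to $0$ and rescale its distance from the boundary to $1$. The estimates of Step 1 are scale invariant. So, along a subsequence, the domains, the surfaces and both solutions converge.

The limit of $h-\tilde h$ attains its maximum $M$ at $0$, and is therefore constant by Lemma 4.1. But by (4.1) there are points at bounded hyperbolic distance from $z_n$ where $h<M/2$. This is a contradiction, so $h=\tilde h$.

*Step 3: uniqueness for the continuous problem.* Let $h_g$ be any solution. Let $h^+$ and $h^-$ be the limits obtained from discrete approximations of $\Omega$ with the black arc slightly enlarged or shortened at both ends. Such approximations are constructed by following smooth interior curves with paths of black or white diagonals.

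The upper limits of $h_g-h^+$ and $h^--h_g$ are nonpositive at every prime end. Lemma 4.1 gives $h^-\le h_g\le h^+$. As the shifts tend to zero, a diagonal argument and Step 2 give $h^\pm\to h$. Thus $h_g=h$.

Since $|\nabla\vartheta|\le\kappa<1$, the form $dh_f$ determines $f^2$. Nonzero $\vartheta$-holomorphic functions have discrete zeros, so $g=\pm f$. The assertions about maximal $\vartheta$ follow from Lemma 4.2. ∎

## 5. Convergence of the spin fermion

The spin fermion of [CS, §2.2] satisfies the Riemann condition at all half-quads of a white boundary except one. Complete that half-quad to a quad. The result is a Dobrushin domain whose black arc is a single vertex.

By the maximum principle, admissible functions in a Dobrushin domain form a one-dimensional space. So the spin fermion is a real multiple of our $F^\delta$, and Theorem B applies to it.

*Proof of Theorem B.* We have $H^\delta(z_0)>0$. Otherwise, by Corollary 3.8, $H^\delta$ would vanish at a black vertex. Then $X_F=0$ on its edges and $F=0$ on its quads, and this would propagate to the black arc.

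Normalize $H^\delta(z_0)=1$. Let $\chi:\mathbb D\to\Omega^\delta$ be conformal with $\chi(0)=z_0$, so that the black arc shrinks to the point $1$. We claim that $H^\delta\circ\chi\le C(\varepsilon)$ outside $B(1,\varepsilon)$.

Let $M>0$ be a value taken there. By Lemma 3.1, a simple polygonal arc $\Gamma$ joins the corresponding point to the black arc or a marked edge, with $H^\delta\ge M/2$ along it. If $\Gamma$ meets $\chi(B(0,\frac12))$, Corollary 3.8 bounds $M$.

Otherwise $\Gamma$ has harmonic measure at least $c(\varepsilon)$ in $\Omega^\delta\setminus\Gamma$, seen from $z_0$. Apply Proposition 3.9 to $(M/2-H^\delta)_+$ in this slit domain. It gives a point where $H^\delta\ge M/4$, at hyperbolic distance at most $C(\varepsilon)$ from $z_0$. Corollary 3.8 again bounds $M$, which proves the claim.

Theorem 3.5 and (A2) now give subsequential limits $f$. By Proposition 3.9, $h_f$ tends to zero at all prime ends except $a$. By Lemma 4.2, it is a nonnegative harmonic function of $\zeta$. Since $h_f(z_0)=1$, it equals $\operatorname{Im}\Psi$. ∎

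## 6. Crossing probabilities

Let $a_1,\dots,a_4$ be the marked edges, with $(a_2a_3)$ and $(a_4a_1)$ black. We use two admissible functions from [CS, §6]. Their construction depends only on the loop weights and the sign rule.

The first function, $G$, is the fermion obtained after joining $a_1$ to $a_4$ by an external arc. Its primitive equals $0$ on the white arcs, $1$ on $(a_2a_3)$ and $m^2$ on $(a_4a_1)$, where
$$m=\frac{\mathrm P}{\mathrm P+\sqrt2\,(1-\mathrm P)} .$$

The second function, $F$, is a combination of two such fermions that vanishes at $a_4$. Its primitive has the values $0,1,\varkappa,\varkappa$ on the successive arcs starting with $(a_1a_2)$, where
$$\varkappa=\left(\frac{s^2+\sqrt2\,s}{s^2+\sqrt2\,s+1}\right)^2,\qquad s=\frac{\mathrm P}{1-\mathrm P}. \tag{6.1}$$

**Lemma 6.1.** *The two black arcs are joined by a curve on which $H_G\ge m^2$.*

*Proof.* We may assume that $m>0$. List in order the edges having a black endpoint on $(a_4a_1)$. Together with the external arc they are crossed by a simple loop. So, with roots matched along the list, $X_G$ has opposite nonzero values at its two ends.

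Some consecutive values therefore satisfy $X_1X_2\le0$ and $X_2\ne0$. By admissibility, these two edges belong to an inner quad. If $X_1X_2<0$, then $H_G$ increases along the bisector, by (3.2). If $X_1=0$, then $X_0\neq0$ by (2.1). In that case $H_G$ is constant along the first edge and increases along the next side of the quad.

In both cases we reach the set $\{H_G>m^2\}$. By Lemma 3.1, each component of this set leads to $(a_2a_3)$. ∎

*Proof of Theorem C(1).* Consider the two conformal radii from the given point to the midpoints of the white arcs. By Proposition 3.9, $H_G\le\frac12$ near their ends. Corollary 3.8, applied to $1-H_G$, gives $H_G\le1-c(t)$ along the rest.

These radii separate the black arcs. By Lemma 6.1, $m^2\le1-c(t)$, which bounds $\mathrm P$ away from $1$. Exchanging the colors bounds it away from $0$. ∎

*Proof of Theorem C(2).* This deduction is standard; compare [DGP, Proposition 2.10] and [Ch, §5.6]. Take a discretized rectangle of fixed shape and size comparable to $r$ inside the annulus. Give it black short sides and white long sides.

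By (1), its middle third has a lengthwise black crossing with probability at least $c$. Condition on the configuration outside the two end quarters. By (1) and comparison of boundary conditions, both quarters have transversal white crossings with probability at least $c$. Here wiring the two black arcs together changes probabilities by only a bounded factor.

Given the outermost such white crossings, the configuration between them has free boundary conditions. It is dominated by the free measure in the annulus. Under that measure, the middle third is therefore crossed with probability at least $c^2$. The FKG inequality combines boundedly many such crossings into a circuit. ∎

*Proof of Theorem C(3).* The primitives of $F$, $G$ and $F+G$ have bounded boundary values. As in §4.2, pass to a subsequence along which these functions and their boundary values converge. Let $f,g$ be the limits of $F,G$.

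By Proposition 3.9 and Lemma 4.2, the three limiting primitives are bounded harmonic functions of $\zeta$ with piecewise constant boundary values. Take a half-plane coordinate $w$ in which the marked points $w_j$ are finite. In this coordinate,
$$\hat f^{\,2}=\frac{P_1}{\Pi},\qquad \hat f\hat g=\frac{P_2}{\Pi},\qquad \hat g^{\,2}=\frac{P_3}{\Pi},\qquad \Pi=\prod_{j=1}^4(w-w_j).$$
The $P_k$ are polynomials of degree at most two, and the residues are proportional to the jumps of the boundary values.

We have $P_1\not\equiv0$ and $P_1(w_4)=0$. By part (1), $P_3(w_4)\ne0$. Since $P_1P_3=P_2^2$, it follows that $P_1=\mathrm{const}\cdot(w-w_4)^2$. Moving the marked points to $0,1-u,1,\infty$ gives
$$\hat f^{\,2}\,dw=\frac{\mathrm{const}\cdot dw}{w\,(w-1+u)(w-1)} .$$
The residues at $0$ and $1-u$ have ratio $-u$, while the corresponding jumps have sizes $\lim\varkappa$ and $1$. Hence $\varkappa\to u$, and inverting (6.1) gives the formula. ∎

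## 7. Convergence of interfaces

Our crossing estimates say nothing below scale $\delta$. We therefore use the criterion (A5) of Sheffield and Sun, which needs no a priori tightness. Since $\zeta$ is quasiconformal, (A3) and (A4) also hold for $\vartheta$-conformal maps.

*Proof of Theorem D. Step 1: the chordal driving function.* After $n$ steps, the rest of the curve is the interface of a Dobrushin domain $\Omega_n$. Roots are matched starting from $b$, so its fermion $F_n(z)$ is a martingale while $z$ remains inside $\Omega_n$.

Let $g_n,t_n,W_n$ be the Loewner map, time and driving value of the image curve. Stop when $t_n\ge T$ or $|W_n|\ge M$. Each step has diameter $O(\delta)$. By (A4), the increments of $t_n$ and $W_n$ are uniformly $o(1)$. Moreover, $\Omega_n$ has the same Carathéodory limits as the slit domain.

Fix $w=iY$ with $Y\ge10(M+\sqrt T)$, and let $z\in\Omega$ be its limiting preimage. Theorem A, Lemma 4.2 and Carathéodory compactness show that, uniformly up to the stopping time,
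$$\frac{\hat F_n(z)}{\sqrt{\partial_\zeta\Phi(z)}}=s_n\left(\frac{w\,g_n'(w)}{g_n(w)-W_n}\right)^{1/2}+o(1)=s_n\left(1+\frac{W_n}{2w}+\frac{3W_n^2-16t_n}{8w^2}+O(Y^{-3})\right)+o(1).$$
Here $s_0=1$, the signs $s_n=\pm1$ are the same for all $Y$ in any fixed bounded range, and the constants depend on $M,T$.

Optional stopping at the first change of sign bounds the probability of such a change by $O(1/Y)+o(1)$. Since $Y$ is arbitrary, this probability tends to zero.

Now take imaginary and real parts, and let $Y\to\infty$ sufficiently slowly as $\delta\to0$. Both $W_n$ and $W_n^2-\frac{16}3t_n$ differ from martingales by errors whose suprema tend to zero in every $L^q$, $q<\infty$. The Skorokhod embedding argument of [LSW, §3.3] gives convergence of the stopped driving function to stopped $\sqrt{16/3}\,B_t$. Letting $M,T\to\infty$ gives locally uniform convergence in law.

*Step 2: radial driving functions.* Fix $w\in\mathbb H$. Almost surely SLE(16/3) misses $w$ and swallows it at a finite time $\tau$. Before $\tau$, the radial capacity and driving function seen from $w$ depend continuously on the chordal driving function. As $t\uparrow\tau$, the harmonic measure from $w$ of one of the two arcs tends to zero.

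Stop the discrete curve when one arc, say the black one, first has harmonic measure at most $\eta$. Map the remaining domain to $\mathbb D$, sending the observation point to $0$. It suffices to show that the rest of the curve has small diameter in $\mathbb D$ with high probability, as $\delta\to0$ and then $\eta\to0$. It then changes the radial capacity and driving function only slightly.

By (A3), a crosscut of small spherical diameter separates the black arc from the observation point. Use (A4) as in the proof of Proposition 3.9. To travel a fixed distance in $\mathbb D$, the black cluster must cross, beyond this crosscut, a Euclidean annulus of inner radius at least $C\delta$. The ratio of its radii tends to infinity as $\eta\to0$.

Beyond the crosscut the boundary is free. By comparison of boundary conditions and the dual of Theorem C(2), each dyadic subannulus is crossed with conditional probability at most $1-c$. So the probability of crossing the whole annulus tends to zero.

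Thus the radial capacities and driving functions converge in law for every $w$. By symmetry, the same holds for the reversed curves. Now (A5) completes the proof. ∎

## Appendix. Quoted estimates

### A.1. The backward random walk

Suppose that no edge is vertical. Let $\phi_1<\dots<\phi_{n+1}=\phi_1+\pi$ be the arguments of the matched roots around a vertex $v$, and let $q_k$ be the quad between $\phi_k$ and $\phi_{k+1}$.

S-holomorphicity says that $\Delta\operatorname{Re}F=\tan\phi_k\cdot\Delta\operatorname{Im}F$ across the $k$-th edge. So, in a simply connected region, a real function $\omega$ is the imaginary part of an s-holomorphic function exactly when
$$\sum_k(\tan\phi_{k+1}-\tan\phi_k)\,\omega(q_k)=0\quad\text{at each vertex }v.$$

The coefficients sum to zero, and only one is negative, say at the quad $q(v)$. The four half-angles of a quad tile $\mathbb R/\pi\mathbb Z$, so $v\mapsto q(v)$ is a bijection. The relation thus says that $\omega$ is harmonic for a Markov chain that jumps from $q(v)$ to the other quads at $v$. This is the jump chain of the backward walk on the S-graph $z+iQ$.

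The following facts require only (Lip). See [CLR, Proposition 4.17 and §6, in particular Propositions 6.11 and 6.13] and, for s-embeddings, [Ch, §§2.5–2.6].

**(A1) Uniform crossing.** If $r\ge C\delta$ and $|z-z'|\le2r$, the chain started at $z$ hits $B(z',r)$ before leaving $B(z,Cr)$ with probability at least $c$.

**(A2) Hölder estimate.** If $F$ is s-holomorphic in $B(z,R)$ and $C\delta\le r\le R$, then
$$\operatorname{osc}_{B(z,r)}F\le C(r/R)^\beta\operatorname{osc}_{B(z,R)}F .$$

### A.2. Conformal maps and Loewner curves

Let $\chi:\mathbb D\to D$ be conformal, with $\chi(0)=0$ and $\operatorname{dist}(0,\partial D)=1$. The next two statements hold uniformly in $\chi$. They follow from Wolff's lemma and Beurling's estimate; see [Po].

**(A3)** For $|w_0|=1$ and small $\eta$, there is $s\in(\eta,\sqrt\eta)$ such that $\chi(\mathbb D\cap\partial B(w_0,s))$ has spherical length at most $C|\log\eta|^{-1/2}$.

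**(A4)** If a connected set $S\subset D$ has small spherical diameter, then $\chi^{-1}(S)$ has small diameter.

**(A5)** [SS, Theorem 1.1.] Consider random simple curves joining two fixed boundary points of a disc. Suppose that, seen from each point of a countable dense set, their total radial capacities and radial driving functions converge jointly in law, uniformly, to those of chordal SLE with a parameter less than $8$. Suppose the same for the reversed curves. Then the curves converge in law to that SLE, uniformly up to reparametrization.
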